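\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\dm}[1]{\frac{\mathrm{d}#1}{#1}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Norm dependent positive definite functions beyond $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Misiewicz conjectured that if $f(\|x\|)$ is positive definite for some nonconstant continuous $f$, then the underlying space is isometric to a subspace of $L_p$ for some $p\in(0,2]$. We disprove this conjecture in every dimension $n\ge2$, by convex examples when $n\ge 3$, and also in infinite dimension. The proof writes the Fourier transform along each ray as a Mellin convolution. It yields a converse to Koldobsky's $L_0$ theorem for strict embeddings, under a Dini condition that is sharp. We also answer negatively Koldobsky's question whether a normed space that embeds in $L_{-p}$ embeds in $L_{-q}$ for $q>p$. Convex $k$-intersection bodies are $m$-intersection bodies in all dimensions only if $k$ divides $m$.
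\end{abstract}

\section{Introduction}

The subject of this article is the identity in law
\begin{equation}\label{E:Eaton}
\langle x,X\rangle\overset{d}{=}\|x\|\,Y\qquad\text{for all }x\in\R^n,
\end{equation}
where $n\ge2$. Here $X$ is a random vector in $\R^n$, and $Y$ is a real random variable that is not almost surely zero. The function $\|\cdot\|$ is a \emph{quasi-norm}: it is even, continuous, homogeneous of degree one and positive away from the origin. If \eqref{E:Eaton} has a solution, then $\|\cdot\|$ is called a \emph{standard}, and $X$ is called pseudo-isotropic, or an $n$-dimensional version of $Y$. By Bochner's theorem, $\|\cdot\|$ is a standard exactly when
\begin{equation}\label{E:PD}
f(\|x\|)\ \text{is positive definite for some nonconstant continuous }f:[0,\infty)\to\R .
\end{equation}
The problem of describing the solutions of \eqref{E:Eaton} was posed by Eaton \cite{Eaton}. It has its roots in the work of L\'evy and of Schoenberg \cite{Sch}. Let us recall what is known about the standards.

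When $Y$ is symmetric $p$-stable, $0<p\le 2$, the standards are the quasi-norms of the subspaces of $L_p$; see \cite{BDK}.

When $\E|Y|^p<\infty$ for some $p\in(0,2]$, no further standard appears, because then $\|x\|^p=\E|\langle x,X\rangle|^p/\E|Y|^p$.

When $\|\cdot\|$ is the $\ell_q$ norm, all solutions are known for $q=2$ and for $q=1$; see \cite{CKS}. For $n\ge3$ there is no solution if $q=\infty$ \cite{Mis89} or if $2<q<\infty$ (Lisitsky and Zastavnyi; see \cite{Zas}).

Misiewicz \cite{Mis88} conjectured that \emph{every standard is the quasi-norm of a subspace of $L_p$ for some $p\in(0,2]$}; see also \cite{Mis96,Kol11}. The strongest result in this direction that we know of is due to Koldobsky \cite{Kol11}: every standard embeds in $L_0$ in the sense of \cite{KKYY}. Lisitsky \cite{Lis} had obtained this under a logarithmic moment assumption. All three dimensional normed spaces embed in $L_0$, so this necessary condition is not sufficient.

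The scale $L_p$ continues to negative exponents. A space embeds in $L_{-p}$, $0<p<n$, if $\|x\|^{-p}$ is a positive definite distribution. For an integer $p=k$ this means that its unit ball is a $k$-intersection body \cite{Kol05}. Koldobsky asked whether \emph{a normed space that embeds in $L_{-p}$ embeds in $L_{-q}$ for all $q\in(p,n)$}; see \cite{Kol05,Yas,KPZ}. The answer is affirmative when $q\ge n-3$ and when $q$ is a multiple of $p$; see \cite{Kol05,Mil}. The implication in the opposite direction was disproved in \cite{Yas,KZ}.

As far as we know, both problems have remained open. We show that the answer to each is negative:
\begin{enumerate}[(i)]
\item there are standards that embed in no $L_p$, $0<p\le2$, among the quasi-norms on $\R^2$, the norms on $\R^n$ for each $n\ge3$, and the equivalent norms on Hilbert space;
\item if $q/p$ is not an integer and $n$ is large enough, an explicit norm on $\R^n$ embeds in $L_{-p}$ but not in $L_{-q}$.
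\end{enumerate}

Our main tool is taken from the study of fractional diffusions by Chen, Hu, Hu and Huang \cite{CHHH}. They prove that the kernel with Fourier transform $E_{\beta,\beta}(-|\xi|^\alpha)$, $\beta<1$, is nonnegative by factoring it as a Mellin convolution of a stable density and a nonnegative Fox H-function. We keep this factorization. For our quasi-norms there is no stable density, so the first factor is allowed to change sign and to depend on the direction. The second factor is then built to make the convolution positive on all rays at once. It is a geometric series, as in the theorem of Ruzsa and Sz\'ekely \cite{RS} on a single signed kernel. For (ii), Mellin mixtures of stable laws give the positive part. The obstruction is the sign of a binomial coefficient, as in the work of FitzGerald and Horn \cite{FH} on Hadamard powers.

Section \ref{S:Pre} fixes the notation, and Section \ref{S:Main} states the results. The general criteria, Theorems \ref{T:Suff} and \ref{T:Nec}, are proved in Section \ref{S:Mellin}. The counterexamples to Misiewicz's conjecture are treated in Sections \ref{S:Ex} and \ref{S:Hilbert}, and the negative exponents in Section \ref{S:Neg}. Appendix \ref{S:App} lists the classical facts that we use.

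\section{Preliminary}\label{S:Pre}

We write $|x|$ for the Euclidean norm and $\widehat\Phi(\xi)=\int e^{-i\langle x,\xi\rangle}\Phi(x)\ud x$. All embeddings are isometric. The letter $C$ denotes constants that may change from line to line.

Let $\cT$ be the set of even Schwartz functions $\Phi$ such that $\widehat\Phi$ is nonnegative and vanishes near the origin. These functions are real and have integral zero. For $\Phi\in\cT$ and $\Re z>-n$, put
\begin{equation}\label{E:Lambda}
\Lambda_z(\Phi)=\int_{\R^n}\frac{1-\|x\|^z}{z}\,\Phi(x)\ud x,\qquad
\Lambda_0(\Phi)=-\int_{\R^n}\Phi(x)\log\|x\|\ud x .
\end{equation}
This is continuous in $z$. Its value for the Euclidean norm is recalled in \eqref{E:Riesz}.

If $\|\cdot\|$ embeds in $L_p$ with $0<p\le2$, then $e^{-r\|x\|^p}$ is positive definite for all $r>0$. Hence
\begin{equation}\label{E:Lp}
\Lambda_p(\Phi)=\lim_{r\downarrow0}\frac1{pr}\int_{\R^n} e^{-r\|x\|^p}\Phi(x)\ud x\ge0,\qquad\Phi\in\cT .
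\end{equation}
By \cite{KKYY}, embedding in $L_0$ is equivalent to $\Lambda_0\ge0$ on $\cT$.

\begin{definition}
A quasi-norm \emph{embeds strictly in $L_0$} if there is $c>0$ such that
\[
\Lambda_0(\Phi)\ge c\int_{\R^n}|\xi|^{-n}\widehat\Phi(\xi)\ud\xi\qquad\text{for all }\Phi\in\cT .
\]
\end{definition}

A \emph{modulus} is a nondecreasing function $\omega:(0,\infty)\to(0,\infty)$ such that $\omega(0+)=0$ and $\omega(t)/t$ is nonincreasing. In particular,
\begin{equation}\label{E:mod}
\omega(at)\le(1+a)\,\omega(t),\qquad a,t>0 .
\end{equation}
It is a \emph{Dini modulus} if $\int_0^1\omega(t)\ud t/t<\infty$. A quasi-norm is of class $C^{n-1,\omega}$ if it is $C^{n-1}$ on $\R^n\setminus\{0\}$ and its derivatives of order $n-1$ have modulus of continuity $O(\omega)$ on compact subsets of $\R^n\setminus\{0\}$.

The \emph{Mellin convolution} of two functions on $(0,\infty)$ is
\[
(\tau\star\kappa)(R)=\int_0^\infty\tau(r)\,\kappa(R/r)\,\dm r .
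\]
A \emph{weight} is a nondecreasing function $W:(0,\infty)\to[1,\infty)$ such that $W(ab)\le W(a)W(b)$, and $W(R)=O(R^\delta)$ as $R\to\infty$ for every $\delta>0$. The constant function $1$ is a weight. With $[\kappa]_W=\int_0^\infty|\kappa(r)|W(r)\ud r/r$, we have $[\tau\star\kappa]_W\le[\tau]_W[\kappa]_W$.

\section{Main results}\label{S:Main}

\subsection{Standards: a sufficient and a necessary condition}

We begin with a converse to Koldobsky's theorem.

\begin{theorem}\label{T:Suff}
Suppose that a quasi-norm on $\R^n$ has the following two properties:
\begin{enumerate}[(1)]
\item it is of class $C^{n-1,\omega}$ for a Dini modulus $\omega$;
\item it embeds strictly in $L_0$.
\end{enumerate}
Then it is a standard. Moreover, if $W$ is a weight with $\int_1^\infty W(R)\,\omega(1/R)\ud R/R<\infty$, then \eqref{E:Eaton} has a solution $X$ that has a density and satisfies $\E W(|X|)<\infty$.
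\end{theorem}

Section \ref{S:Suff} contains the proof.

\begin{remark}[Dimension three]
Every norm on $\R^3$ of class $C^{2,\omega}$, with $\omega$ a Dini modulus, whose unit sphere has positive curvature is a standard. Indeed, $\|x\|^{1+\delta}|x|^{-\delta}$ is then a norm for small $\delta>0$, so it embeds in $L_0$ by \cite{KKYY}. Together with \eqref{E:Riesz}, this gives property (2).
\end{remark}

The next result strengthens Koldobsky's necessary condition $\Lambda_0\ge0$. Its proof, in Section \ref{S:Nec}, uses the Mellin transform of $|Y|$ and is close in spirit to the multiplicative approach of \cite{Lis}.

\begin{theorem}\label{T:Nec}
If $\|\cdot\|$ is a standard, then there is $s_0>0$ such that
\[
|\Lambda_{is}(\Phi)|\le2\Lambda_0(\Phi)\qquad\text{for all $s\in[-s_0,s_0]$ and $\Phi\in\cT$.}
\]
\end{theorem}

\subsection{Counterexamples to Misiewicz's conjecture}

Call $V:[0,\infty)\to[0,\infty)$ \emph{admissible} if it is smooth, concave, increasing and unbounded, if $V(0)=0$, $V'\le1$ and $V'(\infty)=0$, and if its derivatives of every positive order are bounded. Then
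\begin{equation}\label{E:omega}
\omega(t)=\exp\bigl(-V(\log^+(1/t))\bigr)
\end{equation}
is a modulus. Set
\[
h(u)=\sum_{j\ge1}4^{-j}\cos(u/j),\qquad g(t)=|t|^{n-1}\omega(|t|)\,h(\log|t|),\qquad g(0)=0,
\]
and define
\begin{equation}\label{E:Ex}
\|x\|=|x|\exp\bigl(\ep\,g(x_1/|x|)\bigr).
\end{equation}

\begin{theorem}\label{T:Ex}
Let $n\ge2$, let $V$ be admissible, and let $\ep>0$ be small enough.
\begin{enumerate}[(a)]
\item The quasi-norm \eqref{E:Ex} is of class $C^{n-1,\omega}$, and it is a norm if $n\ge3$. It embeds strictly in $L_0$ if $\omega$ is a Dini modulus or if $n$ is odd.
\item It does not embed in $L_p$ for any $p\in(0,2]$.
\item It is a standard if and only if $\omega$ is a Dini modulus.
\end{enumerate}
Furthermore, let $\Psi\ge0$ be nondecreasing on $[0,\infty)$, with $\Psi(R)=O(R^\delta)$ as $R\to\infty$ for every $\delta>0$. Then $V$ and $\ep$ can be chosen so that, in addition, \eqref{E:Eaton} has a solution with $\E\Psi(|X|)<\infty$.
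\end{theorem}

We prove this in Section \ref{S:Ex}.

\begin{remark}
For $V(u)=\gamma\log(1+u/\gamma)$, the quasi-norm \eqref{E:Ex} is a standard if and only if $\gamma>1$. Each $\gamma>1$ thus gives a counterexample to the conjecture. The theorem is sharp in three respects.
\begin{enumerate}[(1)]
\item No convex example exists for $n=2$, since every normed plane embeds in $L_1$.
\item A finite moment of positive order forces an embedding in some $L_p$. By the last assertion, no moment condition of subpolynomial growth does.
\item For odd $n$, parts (a) and (c) show that Theorem \ref{T:Suff} fails for every modulus \eqref{E:omega} that is not Dini.
\end{enumerate}
We do not obtain an intrinsic description of all standards.
\end{remark}

\subsection{The infinite dimensional case}

In infinite dimension we take \eqref{E:PD} as the definition of a standard. There the conjecture fails even for real analytic norms.

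\begin{theorem}\label{T:Hilbert}
The real Hilbert space $\ell_2$ has an equivalent norm, real analytic away from the origin, that is a standard but does not embed in $L_p$ for any $p\in(0,2]$.
\end{theorem}

The norm is constructed in Section \ref{S:Hilbert}.

\subsection{Negative exponents and intersection bodies}

\begin{theorem}\label{T:Neg}
Let $0<p<n$ and let $\ep>0$ be small enough. Then
\begin{equation}\label{E:Neg}
\|x\|=\Bigl(\frac1n\sum_{i=1}^n\bigl(|x|+\ep|x_i|\bigr)^{-p}\Bigr)^{-1/p}
\end{equation}
is a norm on $\R^n$, and the following holds for $0<q<n$.
\begin{enumerate}[(a)]
\item If $q/p$ is an integer, then the norm embeds in $L_{-q}$.
\item If $q/p$ is not an integer and $n\ge q+2\lceil q/p\rceil+2$, then it does not embed in $L_{-q}$.
\end{enumerate}
\end{theorem}

The proof is in Section \ref{S:Neg}.

\begin{remark}
Let $k<m$ be positive integers. Together with the known case of multiples, the theorem shows that every origin symmetric convex $k$-intersection body, in every dimension $n>m$, is an $m$-intersection body if and only if $k$ divides $m$. For instance, $\R^9$ contains a convex $2$-intersection body that is not a $3$-intersection body. No such body exists for $n\le6$. We do not know the answer for $n=7,8$.
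\end{remark}

\section{Mellin convolutions: the general criteria}\label{S:Mellin}

\subsection{Proof of Theorem \ref{T:Suff}}\label{S:Suff}

We need two lemmas. The first is a version of the theorem of \cite{RS} that is uniform over a family of kernels.

\begin{lemma}\label{L:RS}
Let $c>0$, let $W$ be a weight, and let $w\ge0$ satisfy $[w]_W<\infty$. There is a bounded function $\tau\ge0$, with $[\tau]_1=1$ and $[\tau]_W<\infty$, such that $\tau\star\kappa>0$ for every real measurable $\kappa$ with
\[
|\kappa|\le w\qquad\text{and}\qquad\int_0^\infty\kappa(r)\,\dm r\ge c .
\]
\end{lemma}

\begin{proof}
Let $w_A$ equal $w$ outside $[1/A,A]$ and zero on this interval. Choose $A>1$ with $[w_A]_W\le c/4$, and then $\delta>0$ with $(A^\delta-1)[w]_1\le c/4$. Put
\[
e(R)=\min(R,1/R)^\delta,\qquad\nu=2w_A/c .
\]
For $r\in[1/A,A]$ we have $|e(R/r)-e(R)|\le(A^\delta-1)e(R)$. Also $\int_{1/A}^A\kappa\ud r/r\ge3c/4$. Splitting the integral that defines $\kappa\star e$, we get
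\begin{equation}\label{E:step}
\kappa\star e\ \ge\ \frac c2\,e-w_A\star e\ =\ \frac c2\,(e-\nu\star e).
\end{equation}
Let $\tau_0=e+\sum_{j\ge1}\nu^{\star j}\star e$. Since $[\nu]_W\le1/2$ and $[e]_W<\infty$, this series converges uniformly and in the norm $[\cdot]_W$. Convolve \eqref{E:step} with $\nu^{\star j}\ge0$ and sum over $j$. The right side telescopes, so $\kappa\star\tau_0\ge ce/2$. Take $\tau=\tau_0/[\tau_0]_1$.
\end{proof}

Fix a smooth compactly supported function $\chi$ on $[0,\infty)$ that equals $1$ near $0$. Fix also a smooth $\eta\ge0$, supported in $[1,2]$, with $[\eta]_1=1$. The function
\[
F(a)=\int_0^\infty\chi(ra)\,\eta(r)\,\dm r
\]
is smooth and compactly supported, and $F(0)=1$. For $|\theta|=1$ and $R>0$ define the real kernel
\[
\kappa_\theta(R)=R^n\int_{\R^n}e^{-iR\langle x,\theta\rangle}F(\|x\|)\ud x .
\]

\begin{lemma}\label{L:Ray}
Let $\|\cdot\|$ be of class $C^{n-1,\omega}$ for a Dini modulus $\omega$. Then, uniformly in $\theta$,
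\begin{equation}\label{E:env}
|\kappa_\theta(R)|\le C\min\bigl(R^n,\omega(1/R)\bigr).
\end{equation}
The function $\mu(\theta)=\int_0^\infty\kappa_\theta(R)\ud R/R$ is even and continuous, and
\begin{equation}\label{E:mass}
\Lambda_0(\Phi)=(2\pi)^{-n}\int_{\R^n}|\xi|^{-n}\mu(\xi/|\xi|)\,\widehat\Phi(\xi)\ud\xi,\qquad\Phi\in\cT .
\end{equation}
\end{lemma}

\begin{proof}
The bound by $CR^n$ is immediate. The function $\chi(\|x\|)$ has compact support and is constant near the origin. Its derivatives of order $n-1$ therefore have modulus of continuity $O(\omega)$ on $\R^n$. Hence
\[
a_\theta(t)=\int_{\theta^\perp}\chi(\|y+t\theta\|)\ud y
\quad\text{satisfies}\quad
|a_\theta^{(n-1)}(t)-a_\theta^{(n-1)}(0)|\le C\omega(|t|).
\]
The Fourier transform of $\chi(\|\cdot\|)$ at $\rho\theta$ is $\widehat{a_\theta}(\rho)$. So
\[
\kappa_\theta(R)=\int_0^\infty\rho^{n-1}\widehat{a_\theta}(\rho)\,\eta(R/\rho)\ud\rho
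=i^{1-n}\int_\R a_\theta^{(n-1)}(t/R)\,\zeta(t)\ud t,
\]
where $\zeta(t)=\int_0^\infty e^{-i\rho t}\eta(1/\rho)\ud\rho$ is a Schwartz function with integral zero. We may thus subtract $a_\theta^{(n-1)}(0)$ in the last integral, and \eqref{E:mod} gives \eqref{E:env}. The function $\mu$ is clearly even, and it is continuous by dominated convergence.

Next, Frullani's formula gives $\int_0^\infty(F(ra)-F(r))\ud r/r=-\log a$. The integral of the absolute value is at most $C|\log a|$. Since $\int\Phi=0$, it follows that
\[
\Lambda_0(\Phi)=\int_0^\infty\dm r\int_{\R^n}F(r\|x\|)\,\Phi(x)\ud x .
\]
The Fourier transform of $F(r\|\cdot\|)$ is $|\xi|^{-n}\kappa_{\xi/|\xi|}(|\xi|/r)$. Parseval's identity and Fubini's theorem now give \eqref{E:mass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Suff}]
Take $W=1$ if no weight is given. By \eqref{E:mass} and property (2), $\mu$ is bounded below by a positive constant. By \eqref{E:env} and Lemma \ref{L:RS}, there is a single $\tau$ with $\tau\star\kappa_\theta>0$ for all $\theta$. Put
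\[
f(a)=\int_0^\infty F(ra)\,\tau(r)\,\dm r,\qquad
\varrho(\xi)=(2\pi)^{-n}|\xi|^{-n}(\tau\star\kappa_{\xi/|\xi|})(|\xi|).
\]
Then $f$ is continuous, $f(0)=1$ and $f(\infty)=0$. By \eqref{E:env}, the Fourier transform of $F(r\|\cdot\|)$ is integrable, and its $L_1$ norm does not depend on $r$. Fourier inversion and Fubini's theorem yield
\[
f(\|x\|)=\int_{\R^n}e^{i\langle x,\xi\rangle}\varrho(\xi)\ud\xi .
\]
Since $\varrho\ge0$, a random vector $X$ with density $\varrho$ solves \eqref{E:Eaton}. In polar coordinates, $\E W(|X|)\le C[\tau]_W\sup_\theta[\kappa_\theta]_W<\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{T:Nec}}\label{S:Nec}

\begin{proof}[Proof of Theorem \ref{T:Nec}]
Let $s\ne0$ be real, and put $M(s)=\E|Y|^{is}$, with the convention $0^{is}=0$. By \eqref{E:Eaton},
\begin{equation}\label{E:imag}
\E|\langle x,X\rangle|^{is}=M(s)\,\|x\|^{is}.
\end{equation}
For $\xi\ne0$, the image of $\Phi(x)\ud x$ under $x\mapsto\langle x,\xi\rangle$ is a Schwartz function on $\R$ with Fourier transform $r\mapsto\widehat\Phi(r\xi)$. Formula \eqref{E:Riesz} in dimension one therefore gives
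\[
-\frac1{is}\int_{\R^n}|\langle x,\xi\rangle|^{is}\Phi(x)\ud x=2c_1(is)\int_0^\infty r^{-is}\,\widehat\Phi(r\xi)\,\dm r .
\]
For $\xi=0$ both sides vanish. Integrating \eqref{E:imag} against $\Phi$, we obtain
\begin{equation}\label{E:MellinNec}
M(s)\Lambda_{is}(\Phi)=2c_1(is)\,\E\int_0^\infty r^{-is}\,\widehat\Phi(rX)\,\dm r .
\end{equation}
The integral $\int_0^\infty\widehat\Phi(r\xi)\ud r/r$ is bounded in $\xi$, because it depends only on the direction of $\xi$. As $s\to0$ we have $2c_1(is)\to1$ and $M(s)\to M_0:=P(Y\ne0)>0$. So, by dominated convergence,
\[
M_0\Lambda_0(\Phi)=\E\int_0^\infty\widehat\Phi(rX)\,\dm r .
\]
Now \eqref{E:MellinNec} gives $|M(s)|\,|\Lambda_{is}(\Phi)|\le2|c_1(is)|M_0\Lambda_0(\Phi)$, and the claim follows.
\end{proof}

\section{Proof of Theorem \ref{T:Ex}}\label{S:Ex}

Fix a nonzero even Schwartz function $\phi$ on $\R$ such that $\widehat\phi$ is nonnegative and supported in $\{1\le|\xi|\le2\}$. For $x=(x_1,x')$ and $N\ge1$, let
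\[
\Phi_N(x)=\phi(x_1)\,e^{-|x'|^2/N^2}.
\]
Then $\Phi_N\in\cT$. For each nonzero integer $j$ put
\[
a_j=\frac{4^{-|j|}}2\int_\R|t|^{n-1+i/j}\phi(t)\ud t .
\]
These numbers are absolutely summable, and $a_{-j}=\overline{a_j}$. None of them is zero. Indeed, by \eqref{E:Riesz}, $a_j$ is a nonzero multiple of $\int_1^2\xi^{-n-i/j}\widehat\phi(\xi)\ud\xi$, whose real part is positive since $\log2<\pi/2$.

\begin{lemma}\label{L:Asy}
Fix $z$ with $0\le\Re z\le2$. For the quasi-norm \eqref{E:Ex},
\[
\Lambda_z(\Phi_N)=O(1)-\ep\,|S^{n-2}|\int_1^\infty\rho^z\omega(1/\rho)\Bigl(\sum_{j\ne0}a_j\rho^{-i/j}+b(\rho)\Bigr)e^{-\rho^2/N^2}\dm\rho
\]
as $N\to\infty$. Here $b$ is bounded, does not depend on $N$, and tends to $0$ at infinity.
\end{lemma}

\begin{proof}
Write
\[
\frac{1-\|x\|^z}z=\frac{1-|x|^z}z-|x|^z\,\frac{e^{z\ep g(x_1/|x|)}-1}z ,
\]
with the usual interpretation at $z=0$. The first term contributes $O(1)$ by \eqref{E:Riesz}, because $|\xi|\ge1$ on the support of $\widehat{\Phi_N}$ and $\int\widehat{\Phi_N}=(2\pi)^n\phi(0)$. In the second term, the region $|x'|\le1$ also contributes $O(1)$.

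For $|x'|=\rho\ge1$, the integral in $x_1$ is
\[
J(\rho)=\int_\R(\rho^2+t^2)^{z/2}\,\frac{e^{z\ep g(t_\rho)}-1}z\,\phi(t)\ud t,\qquad t_\rho=\frac t{\sqrt{\rho^2+t^2}} .
\]
Divide the integrand by $\ep\rho^{z-n+1}\omega(1/\rho)$. By \eqref{E:mod}, the quotient is bounded in modulus by $C(1+|t|)^{n+2}|\phi(t)|$. For fixed $t\ne0$ and $\rho\to\infty$, we have $\rho t_\rho\to t$. Also $\omega(|t_\rho|)/\omega(1/\rho)\to1$, because $V'(\infty)=0$. Since $h$ is bounded and Lipschitz, the quotient equals
\[
|t|^{n-1}h(\log|t|-\log\rho)\,\phi(t)+o(1).
\]
The main term integrates to $\sum_{j\ne0}a_j\rho^{-i/j}$. Dominated convergence and polar coordinates in $x'$ finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Ex}]
\emph{Part (a).} The bounds on the derivatives of $V$ and $h$ give
\[
|g^{(l)}(t)|\le C|t|^{n-1-l}\omega(|t|),\qquad0<|t|\le1,\quad0\le l\le n .
\]
Thus $g\in C^{n-1}[-1,1]$. Let $|t-t'|=\delta$. If $\min(|t|,|t'|)\le\delta$, use this bound with $l=n-1$. Otherwise $t$ and $t'$ have the same sign, and we use it with $l=n$, together with the monotonicity of $\omega(t)/t$. In both cases $|g^{(n-1)}(t)-g^{(n-1)}(t')|\le C\omega(\delta)$. So \eqref{E:Ex} is of class $C^{n-1,\omega}$.

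If $n\ge3$, the Hessian of $\|\cdot\|$ at a unit vector $x$ annihilates $x$ and equals $I+O(\ep)$ on $x^\perp$. Hence $\|\cdot\|$ is a norm for small $\ep$.

Put $G(x)=g(x_1/|x|)$. Since $\log\|x\|=\log|x|+\ep G(x)$ and $c_n(0)>0$, the strict embedding follows for small $\ep$ from \eqref{E:Riesz} and the bound
\begin{equation}\label{E:Gbound}
\Bigl|\int_{\R^n}G\,\Phi\ud x\Bigr|\le C\int_{\R^n}|\xi|^{-n}\widehat\Phi(\xi)\ud\xi,\qquad\Phi\in\cT .
\end{equation}
If $\omega$ is a Dini modulus, \eqref{E:Gbound} follows from \eqref{E:mass}, applied to $|x|e^{G(x)}$ and to $|x|$. If $n$ is odd, then $\Delta^{(n-1)/2}G$ is an even locally integrable function, homogeneous of degree $1-n$ and continuous away from $0$. In this case \eqref{E:Gbound} follows from Theorem \ref{A:Hom}(2).

\medskip
\emph{Part (b).} Let $0<p\le2$. Since $V$ is subadditive and $V(u)\le C+pu/2$, we have $N^p\omega(1/N)\to\infty$ and
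\[
\frac{\omega(1/(Nr))}{\omega(1/N)}\le C\max(1,r^{-p/2}),\qquad r\ge1/N .
\]
For fixed $r$ this ratio tends to $1$. Substitute $\rho=Nr$ in Lemma \ref{L:Asy}. By dominated convergence,
\[
\Lambda_p(\Phi_N)=-\frac\ep2\,|S^{n-2}|\,N^p\omega(1/N)\bigl(P(\log N)+o(1)\bigr),
\quad P(u)=\sum_{j\ne0}a_j\,\Gamma\Bigl(\frac{p-i/j}2\Bigr)e^{-iu/j}.
\]
The function $P$ is real and bounded, and its mean over $[0,T]$ tends to $0$. If $\limsup_{u\to\infty}P(u)\le0$, the mean of $|P|$ would also tend to $0$. All coefficients of $P$ would then vanish, which is false. Hence $\Lambda_p(\Phi_N)<0$ for some $N$, and \eqref{E:Lp} rules out an embedding in $L_p$.

\medskip
\emph{Part (c).} If $\omega$ is a Dini modulus, apply part (a) and Theorem \ref{T:Suff}. Otherwise put
\[
I_N(s)=\int_1^\infty\rho^{is}\omega(1/\rho)\,e^{-\rho^2/N^2}\dm\rho,\qquad s\in\R .
\]
Then $I_N(0)\to\infty$ and $|I_N(s)|\le I_N(0)$. The factor $\omega(1/\rho)e^{-\rho^2/N^2}$ is decreasing, so an integration by parts gives $|I_N(s)|\le2/|s|$ for $s\ne0$. Lemma \ref{L:Asy} now shows that, for every $j\ge1$,
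\[
\frac{\Lambda_0(\Phi_N)}{I_N(0)}\to0,\qquad
\frac{\Lambda_{i/j}(\Phi_N)}{I_N(0)}\to-\ep\,|S^{n-2}|\,a_j\ne0 .
\]
By Theorem \ref{T:Nec}, the quasi-norm is not a standard.

\medskip
\emph{Moments.} The function $v(u)=2\log(1+\Psi(e^u))+4\log(1+u)$ is $o(u)$. Choose $1\le b_1<b_2<\cdots$, tending to infinity, with $v(u)\le2^{-l-2}u$ for $u\ge b_l$. Put
\[
V(u)=\sum_{l\ge1}2^{-l}b_l\bigl(1-e^{-u/b_l}\bigr).
\]
On $[b_l,b_{l+1}]$, the term of index $l+1$ is at least $2^{-l-2}u$. So $V\ge v$ on $[b_1,\infty)$, and $V$ is admissible. The function $W(R)=\exp(V(\log^+R)/2)$ is a weight, and $\Psi\le CW$. For large $R$ we have $W(R)\omega(1/R)\le(1+\log R)^{-2}$. Part (a) and Theorem \ref{T:Suff} give the last assertion.
\end{proof}

\section{Proof of Theorem \ref{T:Hilbert}}\label{S:Hilbert}

Let $\psi$ be a nonzero smooth function with $0\le\psi\le1/4$, supported in $[1/3,2/3]$ and symmetric about $1/2$. In this section
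\[
G(t)=\psi(t)\sum_{j\ge1}j^{-4}\cos\bigl(2^j(t-\tfrac12)\bigr).
\]
Then $|G|\le1/2$, the modulus of continuity of $G$ is $O(\log^{-3}(e/\delta))$, and
\begin{equation}\label{E:Ghat}
|\widehat G(2^j)|=\frac1{2j^4}\int\psi(t)\ud t+O(2^{-j}).
\end{equation}
Choose $c>0$ so that $m=c(1+G)$ is a probability density on $[0,1]$. Note that $m\ge1/3$.

Identify $\ell_2$ with $\ell_2\oplus\ell_2$. For $x=(x',x'')$ define
\begin{equation}\label{E:Hnorm}
Q_t(x)=|x|^2+\ep t|x'|^2,\qquad\|x\|=\exp\Bigl(\frac12\int_0^1m(t)\log Q_t(x)\ud t\Bigr).
\end{equation}
We have $\|x\|=|x|\,\gamma(\ep|x'|^2/|x|^2)$, where $\gamma$ is real analytic on $(-1,\infty)$ and $\gamma(0)=1$. The Hessian at a unit vector $x$ annihilates $x$ and equals $I+O(\ep)$ on $x^\perp$. We fix $\ep>0$ so small that \eqref{E:Hnorm} is a norm. It is equivalent to $|\cdot|$ and real analytic away from $0$.

\begin{lemma}\label{L:HStd}
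The norm \eqref{E:Hnorm} is a standard.
\end{lemma}

\begin{proof}
Let $M(s)=\int_0^sm(t)\ud t$ and $U(s)=\int_0^1m(t)\log|s-t|\ud t$. Then
\[
U'(s)=c\log\frac s{1-s}+c\ \mathrm{p.v.}\!\int\frac{G(t)}{s-t}\ud t ,
\]
and $M(s)=cs$ near $0$. By Theorem \ref{A:Zyg}, the functions $m$, $M$, $U$ and $MU'$ have modulus of continuity $O(\omega_1)$ on $[0,1/2]$, where $\omega_1(\delta)=\log^{-2}(e/\delta)$. Put
\[
D_\lambda(s)=e^{-\lambda U(s)}\Bigl(m(s)\cos(\pi\lambda M(s))-\frac1\pi U'(s)\sin(\pi\lambda M(s))\Bigr).
\]
This function is entire in $\lambda$, and $D_0=m$. For $|\Re\lambda|\le1$ and $s,s'\in[0,1/2]$,
\begin{equation}\label{E:Dbound}
|D_\lambda(s)|\le Ce^{C|\lambda|},\qquad|D_\lambda(s)-D_\lambda(s')|\le Ce^{C|\lambda|}\omega_1(|s-s'|).
\end{equation}

The function $e^{-\lambda U}\sin(\pi\lambda M)$ vanishes at $0$, and its derivative is $\pi\lambda D_\lambda$. So, for $0<\lambda<1$, the random variable in Theorem \ref{A:CR} has the density
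\begin{align}
\rho_\lambda(t)&=\lambda\int_0^t(t-s)^{\lambda-1}D_\lambda(s)\ud s\notag\\
&=t^\lambda\Bigl(D_\lambda(t)+\lambda\int_0^1r^\lambda\bigl(D_\lambda(t-tr)-D_\lambda(t)\bigr)\dm r\Bigr)\label{E:rho}
\end{align}
on $(0,1/2]$. By the symmetry of $m$, we have $\rho_\lambda(t)=\rho_\lambda(1-t)$. The same theorem and analytic continuation give
\begin{equation}\label{E:MK}
\|x\|^{-2\lambda}=\int_0^1Q_t(x)^{-\lambda}\rho_\lambda(t)\ud t,\qquad0<\Re\lambda<1,\quad x\ne0 .
\end{equation}

We now take for $F$ the Laplace transform of a lognormal law:
\[
F(a)=\frac1{\sqrt{4\pi}}\int_0^\infty e^{-aR-(\log R)^2/4}\,\dm R
=\frac1{2\pi i}\int_{\Re\lambda=1/2}e^{\lambda^2}\Gamma(\lambda)\,a^{-\lambda}\ud\lambda .
\]
Insert \eqref{E:MK} and use $\Gamma(\lambda)Q^{-\lambda}=\int_0^\infty e^{-RQ}R^\lambda\ud R/R$. For $x\ne0$ this gives
\begin{equation}\label{E:signed}
F(\|x\|^2)=\int_0^1\!\!\ud t\int_0^\infty e^{-RQ_t(x)}\kappa_t(R)\,\dm R,\quad
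\kappa_t(R)=\frac1{2\pi i}\int_{\Re\lambda=1/2}\!e^{\lambda^2}\rho_\lambda(t)R^\lambda\ud\lambda .
\end{equation}

Let $0<t\le1/2$ and insert \eqref{E:rho} in $\kappa_t(R/t)$. The factor $t^\lambda$ cancels. In the first term, and for each fixed $r$ in the second term, the integrand is entire in $\lambda$. We may move the contour to $\Re\lambda=1$ or to $\Re\lambda=-1$. By \eqref{E:Dbound},
\[
|\kappa_t(R/t)|\le w(R):=C\min\Bigl(R,\frac1R\Bigr)+C\int_0^1\min\Bigl(Rr,\frac1{Rr}\Bigr)\omega_1(r)\,\dm r ,
\]
and $[w]_1<\infty$. By Mellin inversion at $\lambda=0$, the first term has integral $D_0(t)$ with respect to $\mathrm{d}R/R$. The second has integral zero, because of the factor $\lambda$. Hence
\[
\int_0^\infty\kappa_t(R)\,\dm R=m(t)\ge\frac13 .
\]

Apply Lemma \ref{L:RS} to the kernels $\kappa_t(\cdot/t)$, $0<t\le1/2$. Mellin convolution commutes with dilations, and $\kappa_t=\kappa_{1-t}$. So we obtain one $\tau$ with $\tau\star\kappa_t>0$ for all $t\in(0,1)$. The function $f(a)=\int_0^\infty F(ra^2)\tau(r)\ud r/r$ is continuous, with $f(0)=1$ and $f(\infty)=0$. By \eqref{E:signed},
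\[
f(\|x\|)=\int_0^1\!\!\ud t\int_0^\infty e^{-RQ_t(x)}(\tau\star\kappa_t)(R)\,\dm R ,
\]
and this extends to $x=0$ by continuity. Each $e^{-RQ_t}$ is positive definite, and hence so is $f(\|x\|)$.
\end{proof}

\begin{lemma}\label{L:HNo}
The norm \eqref{E:Hnorm} does not embed in $L_p$ for any $p\in(0,2]$.
\end{lemma}

\begin{proof}
Suppose that it does, and put $a=p/4$. Then $\exp(-\|x\|^{2a})$ is positive definite, being a mixture of the functions $\exp(-r\|x\|^p)$. By Theorem \ref{A:Sch}, there is a finite measure $\sigma\ge0$ with
\[
\|x\|^{2a}=\int_{[0,1]}\bigl((1-\theta)|x'|^2+\theta|x''|^2\bigr)^a\sigma(\mathrm{d}\theta).
\]
Take $|x'|^2=1/\ep$ and $|x''|^2=z-1/\ep$, where $z>1/\ep$. With $L(z)=\int_0^1m(t)\log(z+t)\ud t$, we get
\[
B(z):=e^{aL(z)}=\int_{[0,1]}\Bigl(\theta z+\frac{1-2\theta}\ep\Bigr)^a\sigma(\mathrm{d}\theta).
\]
This identity continues analytically to $\Im z>0$. Differentiate it twice. Since $a<1$,
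\[
\int_\R|B''(s+iy)|\ud s\le Cy^{a-1}\int\theta^a\sigma(\mathrm{d}\theta)\le Cy^{a-1},\qquad y>0 .
\]

Let $H(z)=\int G(t)(z+t)^{-2}\ud t$. Then
\[
aL''=B''/B-a^2(L')^2,\qquad L''=-\frac c{z(z+1)}-cH .
\]
On the rectangle $-3/4\le s\le-1/4$, $0<y\le1$, both $L$ and $L'$ are bounded, because $m$ is Dini continuous. For $s$ outside this interval, $|H(s+iy)|\le C(1+s^2)^{-1}$. Consequently,
\[
\int_\R|H(s+iy)|\ud s\le Cy^{a-1},\qquad0<y\le1 .
\]
On the other hand, the residue theorem gives, for $N>0$,
\[
\int_\R e^{-iNs}H(s+iy)\ud s=-2\pi Ne^{-Ny}\,\widehat G(-N).
\]
Taking $y=1/N$, we find $|\widehat G(N)|\le CN^{-a}$ for $N\ge1$. This contradicts \eqref{E:Ghat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Hilbert}]
Combine Lemmas \ref{L:HStd} and \ref{L:HNo}.
\end{proof}

\section{Proof of Theorem \ref{T:Neg}}\label{S:Neg}

\begin{lemma}\label{L:Convex}
For small $\ep>0$, the function \eqref{E:Neg} is a norm.
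\end{lemma}

\begin{proof}
Let $A(y)=(n^{-1}\sum_iy_i^{-p})^{-1/p}$. Near $(1,\dots,1)$ this function is smooth, $\partial_iA>0$ and $\sum_i\partial_iA\ge1/2$. For $0<\delta\le1$ put
\[
\ell_i(x)=|x|+\ep\,(x_i^2+\delta|x|^2)^{1/2}.
\]
If $x$ and $v$ are orthogonal unit vectors, then
\[
|\ell_i(x)-1|\le2\ep,\qquad|\partial_v\ell_i(x)|\le2\ep,\qquad\partial_v^2\ell_i(x)\ge1 .
\]
The chain rule gives $\partial_v^2[A(\ell_1,\dots,\ell_n)]\ge1/2-C\ep^2$, where $C$ depends only on $n$ and $p$. Thus, for small $\ep$, the homogeneous function $A(\ell_1,\dots,\ell_n)$ is convex for every $\delta$. Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Neg}]
\emph{Part (a).} Put $\ell_i(x)=|x|+\ep|x_i|$. For $r>0$, the function $e^{-r\ell_i}$ is the characteristic function of a symmetric $1$-stable law. If $q=lp$ with $l\in\N$, then $\|x\|^{-q}$ is an average of products
\[
\prod_{k=1}^l\ell_{i_k}(x)^{-p}=\frac1{\Gamma(p)^l}\int_{(0,\infty)^l}\prod_{k=1}^le^{-r_k\ell_{i_k}(x)}\,r_k^p\,\dm{r_k}.
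\]
These products are locally integrable since $q<n$. By Fubini's theorem they are positive definite distributions.

\medskip
\emph{Part (b).} Let $\lambda=q/p$ and $j=\lceil\lambda\rceil+1$. Exactly one factor of
\[
\beta=\lambda(\lambda-1)\cdots(\lambda-j+1)
\]
is negative and none is zero, so $\beta<0$. The assumption on $n$ reads
\begin{equation}\label{E:dim}
q+j\le n-j .
\end{equation}
Write $x=(y,z)\in\R^j\times\R^{n-j}$. For $z\ne0$ put $\theta=z/|z|$, $u_i=|y_i|/|z|$ and $\langle u\rangle=(1+|u|^2)^{1/2}$. Then $\|x\|^{-q}=n^{-\lambda}|z|^{-q}S_\theta(u)^\lambda$, where
\[
S_\theta(u)=\sum_{i=1}^j\bigl(\langle u\rangle+\ep u_i\bigr)^{-p}+\sum_{i=1}^{n-j}\bigl(\langle u\rangle+\ep|\theta_i|\bigr)^{-p}.
\]
The function $S_\theta^\lambda$ is bounded on $[0,\infty)^j$. Its derivatives of each order are bounded on $[0,1]^j$, uniformly in $\theta$. If $P_\theta$ denotes its Taylor polynomial of degree $j$ at the origin, it follows that
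\begin{equation}\label{E:Taylor}
|S_\theta(u)^\lambda-P_\theta(u)|\le C|u|^{j+1}\qquad\text{for all }u\in[0,\infty)^j .
\end{equation}
Modulo the squares $u_i^2$, we have $S_\theta(u)\equiv S_\theta(0)-p\ep\sum_iu_i$. The coefficient of $u_1\cdots u_j$ in $P_\theta$ is therefore $\beta(-p\ep)^jS_\theta(0)^{\lambda-j}$. Every other monomial of $P_\theta$ omits at least one variable.

Let $\phi$ be as in Section \ref{S:Ex}. Then $\int\phi=0$, and \eqref{E:Riesz} gives
\[
b:=-\int_\R|t|\,\phi(t)\ud t=\frac1\pi\int_\R\xi^{-2}\widehat\phi(\xi)\ud\xi>0 .
\]
Define
\[
J(z)=\int_{\R^j}\|(y,z)\|^{-q}\,\phi(y_1)\cdots\phi(y_j)\ud y .
\]
This function is locally integrable because $q<n$. The monomials that omit a variable contribute nothing to it. So \eqref{E:Taylor} yields
\[
J(z)=\beta\,n^{-\lambda}(p\ep b)^jS_\theta(0)^{\lambda-j}\,|z|^{-q-j}+O(|z|^{-q-j-1}).
\]
Since $\beta<0$ and $S_\theta(0)$ lies between two positive constants, there is $c>0$ with $J(z)\le-c|z|^{-q-j}$ for large $|z|$. By \eqref{E:dim}, $|z|^{-q-j}$ is not integrable at infinity in $\R^{n-j}$. Hence
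\[
\int_{\R^n}\|x\|^{-q}\,\phi(y_1)\cdots\phi(y_j)\,e^{-|z|^2/N^2}\ud x\longrightarrow-\infty\qquad\text{as }N\to\infty .
\]
The test functions here have nonnegative Fourier transforms. Thus $\|x\|^{-q}$ is not positive definite.
\end{proof}

\appendix
\section{Some classical results}\label{S:App}

\subsection{Homogeneous functions}

\begin{theorem}[See \cite{GS} and Chapter 3 of \cite{Kol05}]\label{A:Hom}\
\begin{enumerate}[(1)]
\item For $n\ge1$, $\Re z>-n$ and $\Phi\in\cT$,
\begin{equation}\label{E:Riesz}
\int_{\R^n}\frac{1-|x|^z}z\,\Phi\ud x=c_n(z)\int_{\R^n}|\xi|^{-n-z}\,\widehat\Phi\ud\xi,\qquad
c_n(z)=\frac{2^{z-1}\Gamma((n+z)/2)}{\pi^{n/2}\,\Gamma(1-z/2)} .
\end{equation}
\item Let $n\ge2$. If $u$ is even, continuous on $\R^n\setminus\{0\}$ and homogeneous of degree $1-n$, then $\widehat u(\xi)=\pi|\xi|^{-1}\int_{S^{n-1}\cap\xi^\perp}u$.
\end{enumerate}
\end{theorem}

\subsection{Dirichlet means and conjugate functions}

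\begin{theorem}[Cifarelli and Regazzini \cite{CR}]\label{A:CR}
Let $m$ be a bounded probability density on $[0,1]$. Put $M(s)=\int_0^sm(t)\ud t$ and $U(s)=\int_0^1m(t)\log|s-t|\ud t$. For $0<\lambda<1$, let $T\in[0,1]$ be the mean of the Dirichlet process with parameter $\lambda m(t)\ud t$. Then, for $v>0$, $u\ge0$ and $0\le t\le1$,
\begin{align*}
\E(v+uT)^{-\lambda}&=\exp\Bigl(-\lambda\int_0^1m(s)\log(v+us)\ud s\Bigr),\\
P(T\le t)&=\frac1\pi\int_0^t(t-s)^{\lambda-1}e^{-\lambda U(s)}\sin(\pi\lambda M(s))\ud s .
\end{align*}
\end{theorem}

\begin{theorem}[Chapter III of \cite{Zyg}]\label{A:Zyg}
If a compactly supported function has modulus of continuity $\omega$, then the modulus of continuity of its Hilbert transform at $\delta\le1/2$ is at most
\[
C\int_0^\delta\frac{\omega(t)}t\ud t+C\delta\int_\delta^1\frac{\omega(t)}{t^2}\ud t .
\]
\end{theorem}

\subsection{Schoenberg's theorem in two variables}

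\begin{theorem}[See \cite{Res,BCR} and \cite{Sato}]\label{A:Sch}
Let $E:[0,\infty)^2\to[0,\infty)$ be continuous with $E(0)=0$. If $\exp(-E(|x'|^2,|x''|^2))$ is positive definite on $\ell_2\oplus\ell_2$, then $e^{-E}$ is the Laplace transform of a probability measure on $[0,\infty)^2$. If in addition $E$ is homogeneous of degree $a\in(0,1)$, then this measure is strictly $a$-stable, and
\[
E(u_1,u_2)=\int_{[0,1]}\bigl((1-\theta)u_1+\theta u_2\bigr)^a\sigma(\mathrm{d}\theta)
\]
for a finite nonnegative measure $\sigma$.
\end{theorem}

\end{document}
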